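\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb, amsmath, amsthm, mathtools, enumitem}
\usepackage{thmtools, thm-restate}
\usepackage[colorlinks]{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bt}{\mathbf{t}}

\DeclareMathOperator{\Shaf}{Shaf}
\DeclareMathOperator{\Jac}{Jac}
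\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}
\title{Bounds on the Number of Curves with Good Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30; Secondary 14D07, 14G05}
\keywords{Shafarevich conjecture, $p$-adic period map, abelian cover}

\begin{abstract}
Let $K$ be a number field of degree $d$, let $S$ be a finite set of primes of $K$, and let $g\geq 2$. We prove that at most $\exp(c(\log N)^2)$ curves of genus $g$ over $K$ have good reduction outside $S$. Here $N$ is three times the product of the absolute discriminant of $K$ and the norms of the primes in $S$, and $c$ depends only on $g$ and $d$. The main step is a rigidity theorem: the Tate module of one abelian \'etale cover, whose degree is independent of $S$, determines a curve up to $(\log N)^c$ possibilities.
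\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field of degree $d$ and discriminant $\Delta_K$, and let $S$ be a finite set of primes of $K$. For $g\geq2$, let $\Shaf_g(K,S)$ be the set of $K$-isomorphism classes of smooth projective geometrically connected curves of genus $g$ over $K$ with good reduction outside $S$. Shafarevich conjectured that this set is finite, and Faltings \cite{Fal} proved it. The proof leaves open the quantitative form of the conjecture, which asks for a bound on $\#\Shaf_g(K,S)$ as $K$ and $S$ vary. We give such a bound in terms of
\[ N = 3\,|\Delta_K|\prod_{v\in S} q_v, \]
where $q_v$ is the norm of $v$. As far as we know, no bound of any specified growth in $N$ was available for arbitrary $g$.

\begin{restatable*}{thm}{Main}\label{thm:main}
There is a constant $c=c(g,d)$ such that
\[ \#\Shaf_g(K,S)\leq \exp\left(c(\log N)^2\right). \]
If the generalized Riemann hypothesis holds, then $\#\Shaf_g(K,S)\leq N^{c\log\log N}$.
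\end{restatable*}

\noindent The constant $c$ is independent of $S$ and $\Delta_K$, but we do not compute it. Summing over $S$ counts curves by their bad primes.

\begin{restatable*}{cor}{Rational}\label{cor:Q}
Let $X\geq3$. The number of curves of genus $g$ over $\QQ$ whose primes of bad reduction have product at most $X$ is at most $\exp(c(\log X)^2)$, where $c$ depends only on $g$.
\end{restatable*}

\noindent For $M$ prime to $2g-2$, a curve $C$ has a canonical \'etale cover $C_M$ with group $(\Jac C)[M]$. The \emph{type} of a curve with a level $M$ structure consists of the Galois module $(\Jac C)[M]$ and the rational Tate module of $\Jac C_M$, with its actions of the Galois group and the covering group. Theorem~\ref{thm:main} rests on the following statement.

\begin{restatable*}{thm}{Rigid}\label{thm:rigid}
There are an integer $M\geq3$ prime to $2g-2$ and a constant $c$, both depending only on $g$ and $d$, such that at most $(\log N)^c$ elements of $\Shaf_g(K,S)$ admit a level $M$ structure of any given type.
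\end{restatable*}

For curves with special equations, the counting problem reduces to Diophantine equations of classical kinds. See Brumer and Silverman \cite{BS} for elliptic curves, von K\"anel \cite{vK} for hyperelliptic curves, and de Jong and R\'emond \cite{dJR} for cyclic covers of $\PP^1$ of prime degree. For arbitrary curves, Faltings's argument bounds the number of isogeny classes of Jacobians \cite{Del2}. The difficulty lies within an isogeny class, where the estimates of Masser and W\"ustholz \cite{MW} involve the unknown height of a member. The bounds of Ellenberg, Lawrence and Venkatesh \cite{ELV} for integral points on moduli spaces also depend on a height. Over complex function fields, a uniform bound is due to Caporaso \cite{Cap}.

We avoid heights by using the $p$-adic period maps of Lawrence and Venkatesh \cite{LV}. Two further ideas come from earlier work. Long Frobenius orbits make the centralizer of Frobenius small \cite{LV}, and Lawrence and Sawin \cite{LS} produce such orbits from characters of finite order. We also use the Ax--Schanuel theorem \cite{BT,MPT}. Jets of period maps were applied to the Lawrence--Venkatesh method by Urbanik \cite{Urb}, and Booher and Voloch \cite{BV} recover a curve over a finite field from the $L$-functions of an infinite family of abelian covers. Our task is to exclude every positive-dimensional exceptional locus in the moduli space of curves, with no knowledge of its monodromy. We do so by means of a discontinuity, at the trivial character, in the norm of the Kodaira--Spencer map twisted by a unitary character.

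Section~\ref{sec:cup} establishes this discontinuity. Section~\ref{sec:period} deduces that certain equations in the periods of $C_M$ have only isolated solutions, of bounded multiplicity. Section~\ref{sec:disc} transfers this to $p$-adic residue discs and proves Theorem~\ref{thm:rigid}. Section~\ref{sec:types} counts the types and proves Theorem~\ref{thm:main}.

Throughout, $g\geq2$ and $d\geq1$ are fixed. The letter $c$ denotes a positive constant depending only on $g$ and $d$, which may change from line to line.

\section{Notation}
Put $s=3g-3$ and $z=(2g-2)^2$. Only finitely many simple complex Lie algebras have a nontrivial representation of dimension $2g-2$. Hence there is an integer $\kappa\geq2$ such that every simple complex Lie algebra has at most $\kappa$ isomorphism classes of representations of this dimension. Put $k=\kappa^{z+s}+1$. Fix a positive integer $e$ such that
\begin{equation}\label{eq:delta}
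\delta\coloneqq\binom{ek(g-1)+z-1}{z-1}<\binom{e+z}{z}.
\end{equation}
This is possible because the two sides have degrees $z-1$ and $z$ in $e$. A prime number $m$ is \emph{large} if $m>2kdg+1$. A \emph{level} is a nonempty product $M$ of distinct large primes. In particular, $M\geq 3$ and $\gcd(M,2g-2)=1$.

Let $C$ be a curve of genus $g$ with Jacobian $J$. Let $C_M\to C$ be the pullback of $[M]\colon J\to J$ along the map
\[ C\longrightarrow J,\qquad x\longmapsto \cO_C((2g-2)x)\otimes\omega_C^{-1}. \]
It is a $J[M]$-torsor. The displayed map is multiplication by $2g-2$ on first homology, so $C_M$ is geometrically the maximal connected abelian \'etale cover of exponent $M$. The construction works in families over $\ZZ[1/M]$.

Put $\Lambda=(\ZZ/M)^{2g}$ and $R=\ZZ[1/M,e^{2\pi i/M}]\subset\CC$, and let $\widehat\Lambda=\Hom(\Lambda,R^\times)$. A level $M$ structure is an isomorphism $\Lambda\simeq J[M]$. Let $Y_M$ be the fine moduli scheme of curves of genus $g$ with level $M$ structure \cite{DM}. It is smooth and quasi-projective of relative dimension $s$ over $\ZZ[1/M]$, and we extend its scalars to $R$. The first de Rham cohomology of the universal cover $C_M$ splits under $\Lambda$ as $\bigoplus_{\chi\in\widehat\Lambda}\cH_\chi$. The Gauss--Manin connection $\nabla$ preserves each summand. For $\chi\neq1$, the bundle $\cH_\chi$ has rank $2g-2$, and its Hodge subbundle $\cF_\chi$ has rank $g-1$.

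Let $G_K=\Gal(\overline K/K)$. Suppose that $C$ is defined over $K$ and $\lambda$ is a level $M$ structure on $C_{\overline K}$. The Galois action on $J[M]$ gives $\rho\colon G_K\to\Aut\Lambda$. The group $\Pi_\rho=\Lambda\rtimes_\rho G_K$ acts on the rational $\ell$-adic Tate module $V_\ell(C,\lambda)$ of $\Jac C_M$. The \emph{type} of $(C,\lambda)$ is the pair consisting of $\rho$ and the isomorphism class of the $\Pi_\rho$-module $V_2(C,\lambda)$.

\section{Norms of Twisted Cup Products}\label{sec:cup}
In this section, $C$ is a compact Riemann surface of genus $g$, and $\TT=\Hom(H_1(C,\ZZ),U(1))$. We construct a function on $\TT$ which separates the members of some orbit of torsion characters.

Let $L_\chi$ be the flat unitary line bundle attached to $\chi\in\TT$. For $\xi\in H^1(C,T_C)$, let $h(\chi,\xi)$ be the squared Hilbert--Schmidt norm, for the $L^2$ metrics, of the bilinear form
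\[ H^0(\omega_C\otimes L_\chi)\times H^0(\omega_C\otimes L_\chi^{-1})\longrightarrow\CC,\qquad (\omega,\omega')\longmapsto\langle\xi,\omega\omega'\rangle. \]
By Serre duality, this is the squared norm of the cup product $\xi\colon H^0(\omega_C\otimes L_\chi)\to H^1(L_\chi)$, up to a universal constant which we suppress. For $\chi=1$ the form is symmetric, and we denote it by $\beta_\xi$. The map $\xi\mapsto\beta_\xi$ is the differential of the Torelli map.

\begin{lem}\label{lem:jump}
The function $h$ is real analytic on $(\TT\setminus\{1\})\times H^1(C,T_C)$. If $\beta_\xi\neq0$, then $h(\chi,\xi)$ has no limit as $\chi\to1$ in $\TT\setminus\{1\}$.
\end{lem}
\begin{proof}
An antiholomorphic $1$-form $\eta$ gives the flat unitary connection $\mathrm d+\eta-\bar\eta$ on the trivial line bundle. Its monodromy defines a real analytic covering $\eta\mapsto\chi_\eta$ of $\TT$. The space $H^0(\omega_C\otimes L_{\chi_\eta})$ is the kernel $E_\eta$ of $\bar\partial+\eta\wedge$ on $(1,0)$-forms. From the Sobolev space $W^{1,2}$ to $L^2$, this operator is Fredholm of index $g-1$, and it is surjective if $\chi_\eta\neq1$. At such points $E_\eta$ has local real analytic orthonormal frames. The pairing with $\xi$ is integration against a smooth Beltrami differential, so it is continuous on $L^2\times L^2$. This proves the first assertion.

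Fix $\eta\neq0$, and let $t\to0$ through positive reals. By the elliptic estimate, any sequence of orthonormal bases of the spaces $E_{t\eta}$ has a subsequence converging in $L^2$ to $g-1$ orthonormal holomorphic forms. By Stokes's theorem, $\int_C\eta\wedge\omega=0$ for every $\omega\in E_{t\eta}$. Therefore, $E_{t\eta}$ converges to the hyperplane
\[ P_\eta=\Big\{\omega\in H^0(\omega_C) \;\Big|\; \int_C\eta\wedge\omega=0\Big\}. \]
The same holds for $E_{-t\eta}$. Hence $h(\chi_{t\eta},\xi)\to\|\beta_\xi|_{P_\eta}\|^2$. Every hyperplane is of the form $P_\eta$.

By Takagi's factorization, $H^0(\omega_C)$ has an orthonormal basis $\omega_1,\dots,\omega_g$ in which $\beta_\xi$ is diagonal with entries $b_1\geq\dots\geq b_g\geq0$. Here $b_1>0$. If $\omega$ is a unit vector in the span of $\omega_1,\omega_2$, and $P$ is spanned by $\omega,\omega_3,\dots,\omega_g$, then
\[ \|\beta_\xi|_P\|^2=|\beta_\xi(\omega,\omega)|^2+b_3^2+\dots+b_g^2. \]
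The choice $\omega=\omega_1$ and the choice of an isotropic $\omega$ give different limits.
\end{proof}

\begin{prop}\label{prop:separate}
Let $P\subset H^1(C,T_C)$ be a linear subspace on which $\xi\mapsto\beta_\xi$ is injective. The following holds for all but finitely many primes $m$. If $\xi\in P$ is nonzero, and the determinant of $\sigma\in\Aut\TT[m]$ has order greater than $2k$ in $\FF_m^\times$, then there is a nontrivial $\chi\in\TT[m]$ such that the numbers
\[ h(\chi,\xi),\ h(\sigma\chi,\xi),\ \dots,\ h(\sigma^{k-1}\chi,\xi) \]
are pairwise distinct.
\end{prop}
\begin{proof}
Suppose that there are counterexamples $(\xi_m,\sigma_m)$ for infinitely many $m$. Rescale each $\xi_m$ to have norm $1$, and put
\[ \Gamma_m=\{(\chi,\sigma_m\chi,\dots,\sigma_m^{k-1}\chi)\mid\chi\in\TT[m]\}\subset\TT^k. \]
Along a subsequence, $\xi_m$ converges to a nonzero $\xi\in P$, and $\Gamma_m$ converges in the Hausdorff metric to a closed subgroup $\Gamma\subset\TT^k$.

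The group $\Gamma$ is the common kernel of finitely many characters of $\TT^k$. For $m$ sufficiently big, each of them maps $\Gamma_m$ to a subgroup of $U(1)$ lying close to $1$, hence to the trivial group. Thus $\Gamma_m\subset\Gamma$. If $m$ also exceeds the number of components of $\Gamma$, then $\Gamma_m$ lies in the identity component. It follows that $\Gamma$ is connected. The projections $\pi_0,\dots,\pi_{k-1}\colon\Gamma\to\TT$ are surjective, because their images contain $\TT[m]$ for infinitely many $m$.

Each $\ker\pi_i$ has real codimension $2g$, so $\Gamma'=\Gamma\setminus\bigcup_i\ker\pi_i$ is connected and dense in $\Gamma$. Put $h_i(x)=h(\pi_i(x),\xi)$. By continuity, $\prod_{i<j}(h_i-h_j)$ vanishes on $\Gamma'$. By analyticity, $h_i=h_j$ on $\Gamma'$ for some $i<j$. The equality extends by continuity to the complement of $\ker\pi_i\cup\ker\pi_j$.

Suppose that $x\in\ker\pi_i\setminus\ker\pi_j$. Choose a continuous section $\tau$ of $\pi_i$ near $1$ with $\tau(1)=x$. Then $h(\chi,\xi)=h_j(\tau(\chi))$ for $\chi\neq1$ near $1$, and the right side tends to $h_j(x)$. This contradicts Lemma~\ref{lem:jump}. By symmetry, $\ker\pi_i=\ker\pi_j$.

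Consequently, $\pi_j=u\circ\pi_i$ for some $u\in\Aut\TT\simeq\GL_{2g}(\ZZ)$. Since $\Gamma_m\subset\Gamma$, we have $\sigma_m^{j-i}=u$ on $\TT[m]$. Then $(\det\sigma_m)^{j-i}=\pm1$, so $\det\sigma_m$ has order less than $2k$. This is a contradiction.
\end{proof}

\section{Isolated Zeros of Period Maps}\label{sec:period}
This section introduces a projective family of equations in the periods of $C_M$. We show that, for a suitable $M$, all of them have finite multiplicity at every point of $Y_M$.

For a tuple $\bt=(\chi_0,\dots,\chi_{k-1})$ of nontrivial characters of $\Lambda$, put
\[ \cE_\bt=\bigotimes_{i}\bigwedge\nolimits^{g-1}\cH_{\chi_i},\qquad
\cL_\bt=\bigotimes_i\det\cF_{\chi_i}\subset\cE_\bt,\qquad
\cR_\bt=\Sym^e(\cE_\bt^\vee). \]
Near $y\in Y_M(\CC)$, parallel transport of the line $\cL_\bt$ defines a holomorphic map $\Psi_\bt$ to the space $\PP(\cE_{\bt,y})$ of lines in $\cE_{\bt,y}$. Choose \'etale coordinates $u=(u_1,\dots,u_s)$ centered at $y$ and a local generator $\varepsilon$ of $\cL_\bt$. For $w\in\cR_{\bt,y}$, the equation $w\circ\Psi_\bt=0$ is given by the power series
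\begin{equation}\label{eq:taylor}
f_w(u)=w\Big(\sum_{\nu}(\nabla^\nu\varepsilon)(y)\frac{u^\nu}{\nu!}\Big),
\end{equation}
where $\nu$ runs over multi-indices. Modulo $(u)^{n+1}$, this makes sense at points over any ring in which $n!$ is invertible. The ideal generated by $f_w$ does not depend on the choices of $u$ and $\varepsilon$.

\begin{defi}
An automorphism $\sigma$ of $\widehat\Lambda$ is \emph{admissible} if its determinant on $\widehat\Lambda[m]$ has order greater than $2k$ for every prime $m\mid M$. Put $\bt(\sigma,\chi)=(\chi,\sigma\chi,\dots,\sigma^{k-1}\chi)$. A \emph{system} at a geometric point $y$ of $Y_M$ consists of an admissible $\sigma$ and, for each $\chi\neq1$, a subspace
\[ U_\chi\subset\cR_{\bt(\sigma,\chi),y} \]
of codimension $\delta$. Its ideal $I$ is generated by the $f_w$ with $w$ in some $U_\chi$. A system over $\CC$ is \emph{degenerate} if $\dim_\CC\CC[[u]]/I=\infty$.
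\end{defi}

The rank of $\cE_\bt$ is at least $2^k>z$, so the rank of $\cR_\bt$ exceeds $\delta$. The Hilbert function of a projective variety of dimension at least $z$ is at least $\binom{e+z}{z}$ in degree $e$. By \eqref{eq:delta}, the common zero locus of $U_\chi$ in $\PP(\cE_{\bt(\sigma,\chi),y})$ therefore has dimension less than $z$.

Systems are parametrized by a projective $Y_M$-scheme $\mathbf S_M$, a finite disjoint union of products of Grassmann bundles. For $n\geq1$, let $Z_n\subset\mathbf S_M[1/n!]$ be the locus where the quotient by $I+(u)^{n+1}$ has length at least $n+1$. This is an upper bound on the rank of a map of vector bundles, so $Z_n$ is closed. The $n$-th power of the maximal ideal vanishes in a local algebra of length at most $n$. Hence a system outside $Z_n$ satisfies
\begin{equation}\label{eq:finite}
(u)^n\subset I+(u)^{n+1}.
\end{equation}

\begin{lem}\label{lem:closed}
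For all sufficiently big $n$, the set of degenerate systems is $Z_n(\CC)$.
\end{lem}
\begin{proof}
By \eqref{eq:finite} and Nakayama's lemma, a complex system lies outside $Z_n$ if and only if $\dim\CC[[u]]/I\leq n$. Thus the closed sets $Z_n(\CC)$ decrease, and their intersection is the set of degenerate systems. A decreasing sequence of Zariski closed sets stabilizes.
\end{proof}

Let $B$ be a smooth irreducible complex variety with a polarized integral variation of Hodge structure. Let $G$ be the identity component of the Zariski closure of the monodromy group at $b\in B$. The group $G$ is semisimple, and its Lie algebra is a Hodge substructure of the endomorphisms of the fiber \cite[\S4.2]{Del}, \cite{And}. The local period map at $b$ takes values in the flag variety $\cD=G(\CC)\cdot F_b$, where $F_b$ is the Hodge filtration. We need the following case of the Ax--Schanuel theorem.

\begin{thm}[Bakker and Tsimerman; Mok, Pila and Tsimerman]\label{thm:AS}
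Let $A$ be an irreducible analytic germ at $b$ which is Zariski dense in $B$. Let $V$ be the Zariski closure of its image in $\cD$. Then
\[ \dim\cD-\dim V\leq\dim B-\dim A. \]
\end{thm}
\begin{proof}
Apply \cite[Theorem 1.1]{BT} to $B\times V$. If the inequality failed, then $A$ would lie in a proper weak Mumford--Tate subvariety of $B$, and such subvarieties are algebraic.
\end{proof}

For $y\in Y_M(\CC)$ with underlying curve $C$, we identify $T_yY_M$ with $H^1(C,T_C)$, and $\widehat\Lambda$ with $\TT[M]$ in such a way that $\cF_{\chi,y}=H^0(\omega_C\otimes L_\chi)$.

\begin{lem}\label{lem:few}
Let $\gamma$ be a nonconstant holomorphic map from a disc to $Y_M(\CC)$, and let $\xi\in T_{\gamma(0)}Y_M$ be its first nonzero Taylor coefficient of positive order. Suppose that the image of $\Psi_\bt\circ\gamma$ lies in an algebraic set of dimension less than $z$. Then two of the numbers $h(\chi_0,\xi),\dots,h(\chi_{k-1},\xi)$ are equal.
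\end{lem}
\begin{proof}
Each $h(\chi_i,\cdot)$ is a continuous Hermitian form on the tangent bundle of $Y_M(\CC)$. It is therefore enough to prove the conclusion for $\xi=\gamma'(t)$, where $t\neq0$ is small. We may assume that $\gamma'(t)\neq0$ and that $b=\gamma(t)$ lies in the smooth locus $B$ of the Zariski closure of $\gamma$. The germ of $\gamma$ at $t$ is Zariski dense in $B$.

Define $G$, $\cD$ and $V$ as above for the variation $H^1(C_M,\ZZ)$ on $B$. Since $G$ commutes with $\Lambda$, it preserves $H_i=\cH_{\chi_i,b}$. Taking the $\chi_i$-parts of a filtration gives an equivariant map from $\cD$ onto an orbit $\cD'$ in the product of the Grassmannians of the $H_i$. This product embeds in $\PP(\cE_{\bt,b})$. The fibers of $\cD\to\cD'$ all have the same dimension, and the image of $V$ has dimension less than $z$. By Theorem~\ref{thm:AS},
\begin{equation}\label{eq:small}
\dim\cD'<z+\dim\cD-\dim V<z+s.
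\end{equation}

Write the complex Lie algebra of $G$ as a sum of simple ideals $\fg=\bigoplus_j\fg_j$. The Hodge grading comes from an action of a connected group, so it preserves each $\fg_j$. The derivative of the period map along $\xi$ is an element $\theta\in\fg$ of type $(-1,1)$. It acts on $H_i$ by cup product with $\xi$. Since $\theta$ lies in the Lie algebra of the polarization, its adjoint for the Hodge metric is its complex conjugate $\bar\theta\in\fg$. Let $\theta_j$ and $\theta'_j$ be the components of $\theta$ and $\bar\theta$ in $\fg_j$. Distinct simple ideals are orthogonal for every invariant bilinear form. Therefore,
\begin{equation}\label{eq:trace}
h(\chi_i,\xi)=\tr(\theta\bar\theta\mid H_i)=\sum_{j\in\mathcal J}\tr(\theta_j\theta'_j\mid H_i),
\end{equation}
where $\mathcal J$ is the set of $j$ such that $\theta_j\neq0$ and $\fg_j$ acts nontrivially on $\bigoplus_iH_i$.

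The sum of the $\fg_j$ with $j\in\mathcal J$ acts faithfully on $\bigoplus_iH_i$. The corresponding $\theta_j$ have type $(-1,1)$, so they give linearly independent tangent vectors to $\cD'$. Thus $\#\mathcal J<z+s$ by \eqref{eq:small}. The $j$-th term in \eqref{eq:trace} depends only on the isomorphism class of $H_i$ as a $\fg_j$-module, so it takes at most $\kappa$ values as $i$ varies. Hence $h(\chi_i,\xi)$ takes at most $\kappa^{z+s}<k$ values.
\end{proof}

\begin{thm}\label{thm:isolated}
There are a level $M$ and positive integers $n$ and $p_0$, depending only on $g$ and $d$, such that every system in characteristic $p>p_0$ satisfies \eqref{eq:finite}.
\end{thm}
\begin{proof}
Fix a large prime $m_0$. For each level $M$ divisible by $m_0$, let $\Sigma_M\subset Y_{m_0}(\CC)$ be the image of the set of degenerate systems. It is Zariski closed by Lemma~\ref{lem:closed}, since $\mathbf S_M\to Y_M$ is projective and $Y_M\to Y_{m_0}$ is finite \'etale over $\CC$. If $M\mid M'$, a degenerate system of level $M'$ gives one of level $M$ by keeping only the characters of order dividing $M$. Thus $\Sigma_{M'}\subset\Sigma_M$. By the Noetherian property, there is a level $M_0$ such that $\Sigma_M$ is the same set $\Sigma$ for all levels $M$ divisible by $M_0$.

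Suppose that $\Sigma\neq\emptyset$. The zero set of a degenerate system contains a nonconstant holomorphic arc through its base point. Parallel transport gives a degenerate system at every nearby point of the arc. So, when $M_0\mid M$, the arc maps into $\Sigma$.

The Torelli map on $Y_{m_0}(\CC)$ has finite fibers. Hence we can choose a smooth point $y\in\Sigma$ such that $\xi\mapsto\beta_\xi$ is injective on $P=T_y\Sigma$. Let $m$ be any large prime not dividing $M_0$. There is a degenerate system $(\sigma,(U_\chi))$ of level $M_0m$ at a point above $y$. Choose an arc in its zero set. Its leading coefficient is a nonzero vector $\xi\in P$. The zero locus of each $U_\chi$ has dimension less than $z$. By Lemma~\ref{lem:few}, for every nontrivial $\chi\in\TT[m]$, two of the numbers $h(\sigma^i\chi,\xi)$ with $0\leq i<k$ are equal. Since $y$ and $P$ are independent of $m$, this contradicts Proposition~\ref{prop:separate}.

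Thus there are no degenerate systems of level $M=M_0$. By Lemma~\ref{lem:closed}, $Z_n(\CC)=\emptyset$ for some $n$. The scheme $Z_n$ is of finite type over $R$ and has empty generic fiber, so it has points in only finitely many characteristics. Take $p_0$ greater than these characteristics, $M$ and $n$.
\end{proof}

\section{Curves in a Residue Disc}\label{sec:disc}
Fix $M$, $n$ and $p_0$ as in Theorem~\ref{thm:isolated}, with $p_0\geq4(n+1)$. We now count the curves of a given type by sorting them according to their reduction at one auxiliary prime. For $p>p_0$, put $W=W(\overline\FF_p)$. A \emph{divided power series} is a series $\sum_\nu a_\nu u^\nu/\nu!$ with $a_\nu\in W$. These series form a ring, and they converge on $(pW)^s$.

\begin{lem}\label{lem:zeros}
Let $f_1,\dots,f_r$ be divided power series. Suppose that their images in $\overline\FF_p[u]/(u)^{n+1}$ generate an ideal containing $(u)^n$. Then they have at most $n^s$ common zeros in $(pW)^s$.
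\end{lem}
\begin{proof}
For each $j$, some $W[u]$-linear combination of the $f_i$ has the form
\[ Q_j=u_j^n+pP_j(u)+\sum_{|\nu|>n}b_{j,\nu}\frac{u^\nu}{\nu!},\qquad P_j\in W[u],\quad b_{j,\nu}\in W. \]
Let $W'=W[\varpi]$, where $\varpi^{n+1}=p$, and normalize the valuation so that $p$ has valuation $1$. If $n<|\nu|<p$, then $\varpi^{|\nu|-n}/\nu!$ has positive valuation. If $|\nu|\geq p$, its valuation is at least
\[ \frac{|\nu|-n}{n+1}-\frac{|\nu|}{p-1}\geq\frac{|\nu|}{4(n+1)}. \]
Hence $\widetilde Q_j(x)=\varpi^{-n}Q_j(\varpi x)$ lies in the ring $W'\langle x_1,\dots,x_s\rangle$ of restricted power series, and $\widetilde Q_j\equiv x_j^n\pmod\varpi$. The quotient of this ring by $(\widetilde Q_1,\dots,\widetilde Q_s)$ is $\varpi$-adically complete, and its reduction modulo $\varpi$ has dimension $n^s$. It is therefore generated by $n^s$ elements as a $W'$-module, and it has at most $n^s$ $W'$-algebra homomorphisms to $W'$. Distinct common zeros give distinct such homomorphisms.
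\end{proof}

\begin{lem}\label{lem:traces}
Let $C\in\Shaf_g(K,S)$ have a level $M$ structure $\lambda$ with Galois action $\rho$.
\begin{enumerate}[label=(\alph*)]
\item The $\Pi_\rho$-module $V_\ell(C,\lambda)$ is semisimple.
\item Let $v\nmid NM\ell$ and $a\in\Lambda$, and let $\Frob_v\in G_K$ be a Frobenius element above $v$. The trace of $a\Frob_v$ on $V_\ell(C,\lambda)$ is an integer independent of $\ell$, of absolute value at most $c\sqrt{q_v}$.
\item The type of $(C,\lambda)$ determines the $\Pi_\rho$-module $V_\ell(C,\lambda)$ for every $\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
The rational Tate module of an abelian variety over $K$ is a semisimple $G_K$-module \cite[Satz 3]{Fal}. Since $G_K$ has finite index in $\Pi_\rho$, (a) follows. In (b), the element acts through an endomorphism of the reduction of $\Jac C_M$ over $\overline\FF_{q_v}$, so its trace is an integer independent of $\ell$. Some power of this endomorphism equals the same power of Frobenius. By Weil's theorem, its eigenvalues have absolute value $\sqrt{q_v}$. Finally, (c) follows from (a), (b) and the Chebotarev density theorem.
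\end{proof}

\Rigid
\begin{proof}
Choose a prime $p>p_0$ which does not divide $N$ and is a primitive root modulo every prime $m\mid M$. By the prime number theorem in a fixed progression modulo $M$, we can take $p\leq c\log N$. Let $v\mid p$ be a prime of $K$. Then $v\notin S$, the extension $K_v/\QQ_p$ is unramified, and $q=q_v=p^f$ with $f\leq d$. For each prime $m\mid M$, the order of $q^g$ in $\FF_m^\times$ is at least
\begin{equation}\label{eq:order}
\frac{m-1}{dg}>2k.
\end{equation}
Fix a homomorphism $R\to W$ and an embedding of $\overline K$ into an algebraic closure of $W[1/p]$ which induces $v$.

Fix a type, with Galois action $\rho$. A pair $(C,\lambda)$ of this type gives a point of $Y_M(W)$, since $C$ has good reduction at $v$ and $\rho$ is unramified there. This point determines $C$ over $K$. Indeed, two pairs giving the same point are isomorphic over $\overline K$. The isomorphism respecting level structures is unique because $M\geq3$. It is Galois invariant because both pairs have the same $\rho$. The same argument shows that two pairs giving the same point of $Y_M(\overline\FF_p)$ have canonically isomorphic reductions over $\FF_q$.

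The reduced points lie in $Y_M(\FF_{q^b})$, where $b=\#\Aut\Lambda$. There are at most $cq^{bs}\leq(\log N)^c$ such points. It remains to show that at most $n^s$ pairs of our type have a given reduction.

Let $y_0\in Y_M(W)$ come from one of them. Let $\overline C_M$ be the reduction of its cover over $\FF_q$, and put
\[ H=H^1_{\mathrm{cris}}(\overline C_M/W(\FF_q))\otimes_{W(\FF_q)} W[1/p]=\bigoplus_\chi H_\chi,\qquad H_\chi=\cH_{\chi,y_0}[1/p]. \]
The $q$-power Frobenius $\Fr$ of $\overline C_M$ induces a $W[1/p]$-\emph{linear} automorphism $\Phi$ of $H$. For a covering transformation $a\in\Lambda$, we have $\Fr\circ a=\Fr(a)\circ\Fr$. Hence
\[ \Phi(H_\chi)=H_{\sigma\chi},\qquad\text{where }\sigma\chi=\chi\circ\Fr. \]
By the Weil pairing, $\det\sigma=q^g$. Thus $\sigma$ is admissible by \eqref{eq:order}.

Let $y$ come from another pair with the same type and reduction. We use two comparison theorems, in the form recalled in \cite[\S3]{LV}. First, the de Rham cohomology at $y$ and at $y_0$ is identified with $H$, and the resulting isomorphism between them is parallel transport for $\nabla$ \cite{BO}. Write $F_\chi(y)\subset H_\chi$ for the Hodge subspace at $y$. Second, Fontaine's functor $D_{\mathrm{cris}}$ takes the $p$-adic \'etale cohomology of the generic fiber to its crystalline cohomology, with Frobenius and Hodge filtration, compatibly with morphisms and finite unramified base change \cite{Fal2}. By Lemma~\ref{lem:traces}(c), the $p$-adic Tate modules at $y_0$ and $y$ are isomorphic as $\Pi_\rho$-modules. Applying $D_{\mathrm{cris}}$ to their duals over $K_v$ and extending scalars, we obtain $\alpha\in\GL(H)$ such that
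\[ \alpha\Phi=\Phi\alpha,\qquad\alpha(H_\chi)=H_\chi,\qquad\alpha F_\chi(y_0)=F_\chi(y). \]
In particular, with $\alpha_\chi=\alpha|_{H_\chi}$,
\begin{equation}\label{eq:orbit}
F_{\sigma^i\chi}(y)=\Phi^i\alpha_\chi\Phi^{-i}\,F_{\sigma^i\chi}(y_0).
\end{equation}

Fix $\chi\neq1$, put $\bt=\bt(\sigma,\chi)$, and choose generators $\varepsilon_i$ of $\det F_{\sigma^i\chi}(y_0)$. Consider the map
\[ \End(H_\chi)\longrightarrow\cE_{\bt,y_0}[1/p],\qquad
A\longmapsto\bigotimes_{i=0}^{k-1}\Big(\bigwedge\nolimits^{g-1}\Phi^iA\Phi^{-i}\Big)\varepsilon_i. \]
It is homogeneous of degree $k(g-1)$ in the $z$ entries of $A$. Pullback along it sends $\cR_{\bt,y_0}[1/p]$ to the forms of degree $ek(g-1)$ in $z$ variables, which form a space of dimension $\delta$. Hence the kernel contains a direct summand $U_\chi\subset\cR_{\bt,y_0}$ of corank $\delta$. We choose it independently of $y$.

Choose coordinates $u$ at $y_0$, which identify its residue disc with $(pW)^s$. For $w\in U_\chi$, the series $f_w$ in \eqref{eq:taylor} is a divided power series, and \eqref{eq:orbit} shows that $f_w(u(y))=0$. The reduction of $(\sigma,(U_\chi))$ is a system in characteristic $p$, so it satisfies \eqref{eq:finite} by Theorem~\ref{thm:isolated}. By Lemma~\ref{lem:zeros}, there are at most $n^s$ possibilities for $y$.
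\end{proof}

\section{The Number of Types}\label{sec:types}
We count types by the method of Faltings and Serre, using a short list of test primes. Call an extension of $K$ \emph{allowed} if it is Galois and unramified at the finite primes not dividing $2NM$. In the next two lemmas, $r$ is a positive integer depending only on $g$ and $d$.

\begin{lem}\label{lem:fields}
Every allowed extension $L/K$ of degree at most $r$ satisfies $|\Delta_L|\leq N^c$. There are at most $N^c$ such extensions in $\overline K$.
\end{lem}
\begin{proof}
Every prime dividing $\Delta_L$ divides $2NM$, and its exponent is bounded in terms of $[L:\QQ]$ \cite[\S1]{Ser}. The number of fields of a given degree and of absolute discriminant at most $X$ is bounded by a polynomial in $X$ \cite{Sch}.
\end{proof}

For a conjugacy class $\mathcal C\subset\Gal(L/K)$, let $\pi_{\mathcal C}(x)$ be the number of unramified primes of $K$ of norm at most $x$ with Frobenius class $\mathcal C$. An \emph{exceptional zero} of $\zeta_L$ is a real zero $\beta>1-c_0/\log(|\Delta_L|\,n_L^{n_L})$, where $n_L=[L:\QQ]>1$ and $c_0$ is a small absolute constant. There is at most one, and it is simple. By Stark \cite{Sta}, it is a zero of $L(s,\psi)$ for a unique character $\psi\colon\Gal(L/K)\to\{\pm1\}$, and $1-\beta\gg_{n_L}|\Delta_L|^{-1}$. For bounded degree, the main theorem of \cite{TZ} has the following form.

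\begin{thm}[Thorner and Zaman]\label{thm:TZ}
For every $n_0$, there is $A_0$ with the following property. If $n_L\leq n_0$ and $x\geq(2|\Delta_L|)^{A_0}$, then $\pi_{\mathcal C}(x)$ lies between $1/2$ and $2$ times
\[ \frac{\#\mathcal C}{[L:K]}\left(\Li(x)-\psi(\mathcal C)\Li(x^\beta)\right). \]
The term involving $\beta$ is omitted if there is no exceptional zero.
\end{thm}

\begin{lem}\label{lem:test}
There is a set $T$ of at most $c\log N$ primes of $K$, not dividing $2NM$ and of norm at most $N^c$, with the following property. For every allowed $L/K$ of degree at most $r$, every conjugacy class of $\Gal(L/K)$ is the Frobenius class of a prime in $T$. Under the generalized Riemann hypothesis, the norms can be taken to be at most $c(\log N)^3$.
\end{lem}
\begin{proof}
Put $x=N^A$, where $A$ is sufficiently big in terms of $g$ and $d$. Then Theorem~\ref{thm:TZ} applies to all allowed extensions of degree at most $r^2$. By Stark's bound, each $\pi_{\mathcal C}(x)$ is at least $\sqrt x$. Discarding the $O(\log N)$ primes dividing $2NM$ therefore changes these counts by a factor of at most $2$. Let $\mathcal P$ be the set of remaining primes of norm at most $x$.

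We claim that $\mathcal P$ can be partitioned into at most $r$ nonempty sets so that, for each pair $(L,\mathcal C)$ in the lemma, a proportion at least $1/c$ of one of the sets has Frobenius class $\mathcal C$. If no such $L$ has an exceptional zero with $\Li(x^\beta)>\Li(x)/2$, the trivial partition works. Otherwise, let $L_0$ have such a zero, and partition $\mathcal P$ by Frobenius classes in $L_0/K$. We have $1-\beta\ll1/(A\log N)$. Since $\zeta_{LL_0}/\zeta_{L_0}$ is entire and $A$ is big, $\beta$ is also the exceptional zero of every $LL_0$, with character inflated from $L_0$. Choose a conjugacy class $\mathcal C'$ of $\Gal(LL_0/K)$ above $\mathcal C$, and let $\mathcal C_0$ be its image in $\Gal(L_0/K)$. The factors in parentheses in Theorem~\ref{thm:TZ} agree for $\mathcal C'$ and $\mathcal C_0$. Thus $\pi_{\mathcal C'}(x)\geq\pi_{\mathcal C_0}(x)/(4r^2)$, which proves the claim.

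Choose $t$ primes independently and uniformly from each set of the partition. A given pair $(L,\mathcal C)$ is missed with probability at most $(1-1/c)^t$. By Lemma~\ref{lem:fields}, there are at most $N^c$ pairs. Hence some choice with $t=O(\log N)$ misses none.

Under the generalized Riemann hypothesis, Lagarias and Odlyzko \cite{LO} give
\[ \pi_{\mathcal C}(x)=\frac{\#\mathcal C}{[L:K]}\Li(x)+O\left(\sqrt x\log(|\Delta_L|x^{n_L})\right). \]
The same argument then applies with $x=c(\log N)^3$ and the trivial partition.
\end{proof}

\begin{prop}\label{prop:types}
The curves in $\Shaf_g(K,S)$ with level $M$ structure have at most $\exp(c(\log N)^2)$ types. Under the generalized Riemann hypothesis, they have at most $N^{c\log\log N}$ types.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:fields}, there are at most $N^c$ possibilities for $\rho$. Fix one. Let $b=2M^{2g}(g-1)+2$ be the dimension of the Tate modules, and take $T$ as in Lemma~\ref{lem:test} with $r=2^{2b^2}$. Fix $\Frob_v\in G_K$ for each $v\in T$.

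Let $V=V_2(C,\lambda)$ and $V'=V_2(C',\lambda')$, and suppose that $a\Frob_v$ has the same trace on $V$ and $V'$ for all $a\in\Lambda$ and $v\in T$. Let $\mathcal A$ be the $\ZZ_2$-span of the image of $\Pi_\rho$ in $\End V\times\End V'$. Since $\Pi_\rho$ is compact, $\mathcal A$ is free of rank at most $2b^2$. The homomorphism $G_K\to(\mathcal A/2\mathcal A)^\times$ cuts out an allowed extension of degree at most $r$. So every element of its image is the image of a conjugate of some $\Frob_v$ with $v\in T$. As $\Lambda$ is normal in $\Pi_\rho$, the conjugates of the elements $a\Frob_v$ span $\mathcal A/2\mathcal A$. By Nakayama's lemma, they span $\mathcal A$. Thus $V$ and $V'$ have the same character, and they are isomorphic by Lemma~\ref{lem:traces}(a).

By Lemma~\ref{lem:traces}(b), the number of types with the given $\rho$ is at most
\[ \prod_{v\in T}\left(c\sqrt{q_v}\right)^{\#\Lambda}. \]
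Both bounds now follow from Lemma~\ref{lem:test}.
\end{proof}

\Main
\begin{proof}
Every curve in $\Shaf_g(K,S)$ has a level $M$ structure over $\overline K$. Multiply the bounds in Proposition~\ref{prop:types} and Theorem~\ref{thm:rigid}.
\end{proof}

\Rational
\begin{proof}
There are at most $X$ sets $S$ of primes with product at most $X$. Apply Theorem~\ref{thm:main} to each of them, with $N\leq3X$.
\end{proof}

The proof of Theorem~\ref{thm:isolated} obtains $M$ and $n$ from compactness and the Noetherian property, and it gives no numerical value for either. This is why the constant in Theorem~\ref{thm:main} is not explicit.

\begin{qst}
How small can $M$ and $n$ be in Theorem~\ref{thm:isolated}, as functions of $g$ and $d$?
\end{qst}

\begin{thebibliography}{99}

\bibitem{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

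\bibitem{BT} B. Bakker and J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. \textbf{217} (2019), 77--94.

\bibitem{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology. I}, Invent. Math. \textbf{72} (1983), 159--199.

\bibitem{BV} J. Booher and J. F. Voloch, \emph{Recovering algebraic curves from $L$-functions of Hilbert class fields}, Res. Number Theory \textbf{6} (2020).

\bibitem{BS} A. Brumer and J. H. Silverman, \emph{The number of elliptic curves over $\QQ$ with conductor $N$}, Manuscripta Math. \textbf{91} (1996), 95--102.

\bibitem{Cap} L. Caporaso, \emph{On certain uniformity properties of curves over function fields}, Compositio Math. \textbf{130} (2002), 1--19.

\bibitem{dJR} R. de Jong and G. R\'emond, \emph{Conjecture de Shafarevitch effective pour les rev\^etements cycliques}, Algebra Number Theory \textbf{5} (2011), 1133--1143.

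\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge. II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem{Del2} P. Deligne, \emph{Repr\'esentations $\ell$-adiques}, Ast\'erisque \textbf{127} (1985), 249--255.

\bibitem{DM} P. Deligne and D. Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. IH\'ES \textbf{36} (1969), 75--109.

\bibitem{ELV} J. S. Ellenberg, B. Lawrence and A. Venkatesh, \emph{Sparsity of integral points on moduli spaces of varieties}, Int. Math. Res. Not. (2023).

\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{Fal2} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989, 25--80.

\bibitem{LO} J. C. Lagarias and A. M. Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977, 409--464.

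\bibitem{LS} B. Lawrence and W. Sawin, \emph{The Shafarevich conjecture for hypersurfaces in abelian varieties}, arXiv:2004.09046.

\bibitem{LV} B. Lawrence and A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. \textbf{221} (2020), 893--999.

\bibitem{MW} D. Masser and G. W\"ustholz, \emph{Isogeny estimates for abelian varieties, and finiteness theorems}, Ann. of Math. \textbf{137} (1993), 459--472.

\bibitem{MPT} N. Mok, J. Pila and J. Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. \textbf{189} (2019), 945--978.

\bibitem{Sch} W. M. Schmidt, \emph{Number fields of given degree and bounded discriminant}, Ast\'erisque \textbf{228} (1995), 189--195.

\bibitem{Ser} J.-P. Serre, \emph{Quelques applications du th\'eor\`eme de densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981), 123--201.

\bibitem{Sta} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

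\bibitem{TZ} J. Thorner and A. Zaman, \emph{A unified and improved Chebotarev density theorem}, Algebra Number Theory \textbf{13} (2019), 1039--1068.

\bibitem{Urb} D. Urbanik, \emph{Effective methods for Diophantine finiteness}, preprint, 2021.

\bibitem{vK} R. von K\"anel, \emph{An effective proof of the hyperelliptic Shafarevich conjecture}, J. Th\'eor. Nombres Bordeaux \textbf{26} (2014), 507--530.

\end{thebibliography}
\end{document}
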